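\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\newtheorem{remark}[theorem]{Remark}

\title{Ohm's law and a metallic phase in a class C quantum network on $\Z^d$}
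\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a disordered quantum network of symmetry class C on $\Z^d$, $d\ge3$. Neighbouring sites are joined by $n$ channels of transmission probability $t^2$, and each site scatters by an independent Haar-distributed symplectic matrix. A metallic phase for three-dimensional class C networks has been observed numerically, and proving its existence has been an open problem. We show that this network is a metal at the centre of its band once $nt^2$ exceeds a constant depending only on $d$. The mean Landauer conductance of a finite sample obeys Ohm's law up to a relative error $O((nt^2)^{-1/2})$, uniformly in the size and shape of the sample. The density of states is positive at the band centre, and dynamical localisation fails. Since the network is an insulator when $t$ is small, it has a metal--insulator transition for every large fixed $n$.
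\end{abstract}

\maketitle

\section{Introduction}

Attach two electrodes to a disordered solid and send a quantum particle in through one of them. When the disorder is strong, interference traps the particle, and the conductance decays exponentially in the size $L$ of the sample. This is the localisation discovered by Anderson \cite{And58}. When the disorder is weak and the dimension $d$ is at least three, interference is expected to be a small correction at every scale. The conductance should then be that of a classical resistor, of order $L^{d-2}$. Rigorous results on this metallic regime have been much harder to obtain than results on localisation.

Network models, introduced by Chalker and Coddington \cite{CC88}, describe the solid as an array of scatterers joined by directed links. Their class C version \cite{AZ97} models quasiparticles in a disordered superconductor that conserves spin but breaks time-reversal symmetry. Gruzberg, Ludwig and Read \cite{GLR99} found that certain averages in a planar class C network can be computed from percolation. Beamond, Cardy and Chalker \cite{BCC02} and Cardy \cite{Car05} extended this to arbitrary graphs: the mean conductance and the density of states are observables of a classical walk that interacts with its own past.

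This correspondence gives localisation by percolation arguments, and it gives a metal--insulator transition on a tree \cite{BCC02}. It raises the problem of proving that a metallic phase exists on a lattice of finite dimension; see the survey \cite{Car10}. Ortu\~no, Somoza and Chalker \cite{OSC09} observed such a phase in simulations in three dimensions. We know of no earlier proof for a class C network.

The closest rigorous results concern other models. Disertori, Spencer and Zirnbauer \cite{DSZ10} found a quasi-diffusive phase in a three-dimensional hyperbolic sigma model, which is an effective field theory for this kind of problem. Quantum diffusion is known for random band matrices in $d\geq3$ when the band width grows as a power of the system size \cite{DYYY25}. Among classical self-interacting walks, Elboim and Sly \cite{ES22} obtained infinite cycles for the interchange process in $d\ge5$, and Elboim, Gloria and Hern\'andez \cite{EGH25} proved that the Lorentz mirror walk in $d\ge4$ is diffusive up to superpolynomial times. Lefevere and Tasaki \cite{LT26} proved the Ohmic scaling of the conductance for a hierarchical mirror model.

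In this article we prove Ohm's law, with upper and lower bounds, for a class C network on $\Z^d$ whose number of channels does not grow with the sample. The main step resembles the method of frontier departures, which Hammond \cite{Ham13} and Hammond and Hegde \cite{HH19} used for random loop models on trees.

\subsection{The Quantum Network and its Classical Counterpart}

Fix integers $d\ge3$ and $n\ge1$, and a number $t\in(0,1]$. Put
\[
N=2dn,\qquad \mu=nt^2 .
\]
Each nearest-neighbour bond of $\Z^d$ carries $n$ \emph{channels}, and each channel has a \emph{port} at either end. Thus there are $N$ ports at each vertex. We write $x_a$ for the vertex of the port $a$, and $|\cdot|$ for the supremum norm on $\Z^d$. A wave function assigns a vector in $\mathbb C^2$ to each port.

We identify quaternions with real multiples of matrices in $SU(2)$, and write $Sp(N)$ for the compact group of unitary $N\times N$ quaternion matrices. Let $S$ act on the ports at each vertex $x$ by a matrix $S_x$, where the $S_x$ are independent and Haar distributed in $Sp(N)$. Let $V$ act on the two ports of each channel, taken in lexicographic order, by the rotation
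\[
\begin{pmatrix}\sqrt{1-t^2}&-t\\ t&\sqrt{1-t^2}\end{pmatrix}.
\]
One step of the evolution is the random unitary operator $U=SV$. Its spectrum is symmetric under $e^{i\theta}\mapsto e^{-i\theta}$. The point $\theta=0$ is the \emph{band centre}, which represents the Fermi level of the superconductor.

For $0<z<1$, let $G_z=(1-zU)^{-1}$, with $2\times2$ blocks $G_z(b,a)$ indexed by ports. The Hilbert--Schmidt norm is denoted by $\|\cdot\|$. The \emph{density of states} $\rho(\theta)$ is defined by
\[
\int_{-\pi}^{\pi}e^{ik\theta}\rho(\theta)\,d\theta=\tfrac12\,\E\Tr U^k(a,a),\qquad k\in\Z .
\]
We will see that it exists, is continuous, and does not depend on $a$.

A \emph{sample} is a partition of $\Z^d$ into a finite set $\Lambda$ and two electrodes $\Lambda_0,\Lambda_1$, where $\Lambda_1$ is finite and nonempty and no bond joins $\Lambda_0$ to $\Lambda_1$. Its \emph{Landauer conductance} at the band centre is
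\[
g=\big\|V_{\Lambda_0\Lambda}\,(1-SV_{\Lambda\Lambda})^{-1}S\,V_{\Lambda\Lambda_1}\big\|^2 ,
\]
where the subscripts restrict $V$ to ports in the sets indicated. The inverse exists almost surely, as we check in Section~\ref{s.cardy}. The effective conductance of the same sample, when every bond is a unit resistor, is
\[
\cC=\min\Big\{\sum_{\text{bonds }\{x,y\}}\big(f(x)-f(y)\big)^2:\ f=1\text{ on }\Lambda_1,\ f=0\text{ on }\Lambda_0\Big\}.
\]

The classical counterpart of $U$ is a random permutation of the ports. Declare each channel \emph{open} with probability $t^2$, independently. Regard the port $a$ as a directed \emph{edge} from $x_a$ to the other end of its channel if the channel is open, and as a loop at $x_a$ otherwise. Every vertex then has $N$ incoming and $N$ outgoing edges. Match these by a uniform bijection, independently at each vertex, and let $\pi(a)$ be the edge that follows $a$. The orbits of $\pi$ are called \emph{trajectories}. Let $\ell(a)\le\infty$ be the length of the orbit of $a$. For a sample, let $\cN$ be the number of segments of trajectories that run from $\Lambda_1$ to $\Lambda_0$ with all intermediate vertices in $\Lambda$. The symmetries of the classical model act transitively on ports.

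\subsection{Main result}

Constants $C,c>0$ depend only on $d$ and may change from line to line.

\begin{theorem}\label{t.main}
Let $d\ge3$. There is $\mu_0=\mu_0(d)$ such that the following hold for all $n$ and $t$.
\begin{enumerate}
\item If $\mu<1/(2d-1)$, then $\rho(0)=0$ and
\[
\sup_{0<z<1}\E\|G_z(b,a)\|^2\le4\big((2d-1)\mu\big)^{|x_a-x_b|}.
\]
\item If $\mu\ge\mu_0$, then every sample satisfies Ohm's law in the form
\[
\Big|\frac{\E g}{2\mu\,\cC}-1\Big|\le \frac{C}{\sqrt\mu}.
\]
\item If $\mu\ge\mu_0$, then $2\pi\rho(0)\ge1-C/\mu>0$ and $\sup_{0<z<1}\E\|G_z(a,a)-1\|^2\le C/\mu$.
\item If $\mu\ge\mu_0$ and $q>0$, the moments $M_q(k)=\E\sum_b|x_b-x_a|^q\,\|U^k(b,a)\|^2$ satisfy
\[
\liminf_{T\to\infty}\ T^{-q/2}\sum_{k\ge0}e^{-k/T}M_q(k)>0 .
\]
In particular, $M_q$ is unbounded for every $q>2$.
\end{enumerate}
\end{theorem}

For example, the mean conductance between a cube of side $L$ and the exterior of the concentric cube of side $3L$ is of order $\mu L^{d-2}$ for all $L$. For fixed $n\ge\mu_0$, the network passes from an insulator to a metal as $t$ increases from $0$ to $1$.

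Part (1) is the familiar percolation bound; the new statements are (2)--(4). We do not prove that the transition occurs at a single value of $t$, nor that $U$ has absolutely continuous spectrum. We also do not treat the particular single-channel lattice simulated in \cite{OSC09}. Part (2) does hold for a periodic network of the precise kind defined in \cite{BCC02}; see Remark~\ref{r.bcc}.

\subsection{Method of proof: four arguments}

We work with the classical model throughout, and use four arguments.

\medskip
\noindent{\bf I: Insulation by percolation.} A trajectory can cross only bonds that have an open channel. For small $\mu$, these bonds do not percolate.

\smallskip
\noindent{\bf II: A random walk in the complement of the cycles.} Reveal the closed trajectories in a finite region and delete them. Whatever remains, a trajectory entering the region has the same exit law as a Markov random walk on the remaining directed graph. This is Proposition~\ref{p.walk}.

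\smallskip
\noindent{\bf III: Departures from the frontier.} Suppose the deleted cycles damage the lattice badly in some region. Then many of them pass through points on the frontier of the damage. By II, a trajectory at such a point is very likely to depart into the undamaged lattice and never close. Extensive damage is therefore very rare.

\smallskip
\noindent{\bf IV: Cycles carry little current.} Deleting directed cycles gives the walk in II a drift, which could in principle increase the conductance without bound. We show that the contributions of this drift are summable over scales.

\medskip
The conclusions are collected in the next proposition.

\begin{prop}\label{p.classical}
Let $a$ be a port. In parts (2)--(4), suppose that $\mu\ge\mu_0(d)$.
\begin{enumerate}
\item The trajectory of $a$ reaches distance $k$ from $x_a$ with probability at most $2((2d-1)\mu)^k$.
\item $\P(\ell(a)<\infty)\le C/\mu$.
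\item For every sample, $|\E\cN-\mu\,\cC|\le C\sqrt\mu\,\cC$.
\item For all integers $R\ge1$ and $T\ge CR^2/t^2$,
\[
\sum_{k=0}^{T-1}\P\big(k<\ell(a),\ |x_{\pi^k(a)}-x_a|\ge R\big)\ge T/2 .
\]
\end{enumerate}
\end{prop}

We return to the quantum model by two identities, which are deduced from a theorem of Cardy in Section~\ref{s.cardy}.

\begin{prop}\label{p.dictionary}
For every sample, $\E g=2\,\E\cN$. For all ports $a,b$ and all $0<z<1$,
\begin{equation}\label{e.green}
\E\|G_z(b,a)\|^2=2\,\E\sum_{0\le k<\ell(a)}z^{2k}\,\one\{\pi^k(a)=b\}.
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Part (2) follows from Proposition~\ref{p.classical}(3) and the identity $\E g=2\E\cN$. The bound on $G_z$ in part (1) follows from Proposition~\ref{p.classical}(1) and \eqref{e.green}.

Unitarity gives $G_z+G_z^*-1=(1-z^2)G_z^*G_z$. Take the trace of the $(a,a)$ block, recalling that the trace of a quaternion is real, and sum \eqref{e.green} over $b$. This gives
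\[
\E\Tr G_z(a,a)=2-\E z^{2\ell(a)},\qquad\text{and hence}\qquad \E\|G_z(a,a)-1\|^2=2\,\E z^{2\ell(a)},
\]
since $\E\|G_z(a,a)\|^2=2$. Comparing powers of $z$ in the first identity, we find
\[
2\pi\rho(\theta)=1-\sum_{l\ge1}\P(\ell(a)=l)\cos(2l\theta).
\]
Thus $2\pi\rho(0)=\P(\ell(a)=\infty)$. Parts (1) and (3) now follow from Proposition~\ref{p.classical}(1) and (2).

For part (4), put $z=e^{-1/T}$. The Cauchy--Schwarz inequality gives
\[
(1-z)\|G_z(b,a)\|^2\le\sum_{k\ge0} z^k\|U^k(b,a)\|^2 .
\]
Multiply by $|x_b-x_a|^q$ and sum over $b$. By \eqref{e.green} and Proposition~\ref{p.classical}(4) with $R=\lfloor ct\sqrt T\rfloor$, we obtain $\sum_kz^kM_q(k)\ge cR^q$ for all large $T$.
\end{proof}

It remains to prove the two propositions. Proposition~\ref{p.classical}(1) is immediate: a bond has an open channel with probability at most $\mu$, and at most $2(2d-1)^k$ self-avoiding paths of length $k$ start at $x_a$. Part (2) is proved in Section~\ref{s.frontier}, and parts (3) and (4) in Section~\ref{s.ohm}.

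Both of those sections rely on argument II, so we give it here. A \emph{circuit} has finitely many vertices and directed edges, with equal in-degree and out-degree at each vertex. Some edges, called \emph{sources}, have no tail among these vertices, and some, called \emph{sinks}, have no head among them. A \emph{matching} is a choice of bijection from incoming to outgoing edges at each vertex. It splits the edges into cycles and source-to-sink paths, and it is \emph{acyclic} if there are no cycles. We write $e\to e'$ if the trajectory started from $e$ reaches $e'$, allowing $e'=e$.

The \emph{walk} on a circuit leaves each vertex along a uniform outgoing edge, chosen afresh at every visit, and stops at a sink. Let $\cG(e,e')$ be its mean number of visits to $e'$ when started from $e$.

\begin{prop}\label{p.walk}
Suppose that a circuit has an acyclic matching. Then the walk stops almost surely. For a uniform acyclic matching, $\P(e\to e')\le\cG(e,e')$, with equality when $e$ is a source.
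\end{prop}

\begin{proof}
Take a uniform matching with no conditioning. Let $\Pi(e,e')$ be the indicator that $e'$ immediately follows $e$. Then $P=\E\Pi$ is the transition matrix of the walk.

A minor of size at least two of a uniform permutation matrix has mean zero, as is seen by exchanging two rows. The same minor of the mean matrix vanishes, because that matrix has rank one. Since $\Pi$ consists of independent blocks of this kind, every minor of $\Pi$ has mean equal to the corresponding minor of $P$. A minor of $1-\Pi$ is a fixed linear combination of minors of $\Pi$. Therefore
\[
\E\det(1-\Pi)=\det(1-P),\qquad \E\adj(1-\Pi)=\adj(1-P).
\]

Now $\det(1-\Pi)$ is the indicator that the matching is acyclic. So $1-P$ is invertible, the walk stops, and $\cG=(1-P)^{-1}$. The $(e,e')$ entry of $\adj(1-\Pi)$ equals $\one\{e\to e'\}$ if there is no cycle. If there is exactly one cycle, it is the indicator that both $e$ and $e'$ lie on that cycle, and otherwise it is zero. A source lies on no cycle. Dividing the second identity by the first proves the proposition.
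\end{proof}

This is a form of the correspondence between Eulerian tours and spanning trees \cite{AEdB51}, which also underlies the theory of rotor walks \cite{HLM08}. We use it with the following observation. Condition a uniform matching on the set of edges that lie on cycles, and on the trajectories of some sources, and delete all these edges. What is left is a uniform acyclic matching of the remaining circuit.

\section{Sparseness of cycles for high $\mu$}\label{s.frontier}

\subsection{Outline of Proof}

In \cite{Ham13,HH19}, a particle on a tree can close its trajectory only by passing many places where it borders unexplored territory. At each of them it has a definite chance to depart, whatever its history. On $\Z^d$, a departing trajectory meets explored territory again and again, so we need another reason for it to escape. Proposition~\ref{p.walk} provides one. As long as we reveal only cycles, the graph on which the walk moves contains every edge that is not on a cycle. An energy estimate for those edges then bounds the chance of closing, uniformly over the history. This is Lemma~\ref{l.departure}.

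To apply it we need places from which escape is easy. We define good and bad blocks on a sequence of scales, and show in Lemma~\ref{l.blocks} that good blocks conduct well. This is where $d\ge3$ enters. Inside a bad block of level $j$, Lemma~\ref{l.frontier} finds $2^j$ damaged vertices on the frontier, which are well connected to infinity. Lemma~\ref{l.exposed} shows that each of them costs a factor $e^{-c\mu}$ in probability. This outweighs the number of ways to choose them.

\subsection{Proofs}

From now on $\mu$ is large. We fix a finite set $\Lambda\subset\Z^d$, and all estimates are uniform in $\Lambda$.

\begin{notation}
The edges with at least one end in $\Lambda$ form a circuit with vertex set $\Lambda$. Let $H$ be the set of edges on its cycles. An edge $e$ has tail $e^-$ and head $e^+$, and $\nabla_ef=f(e^-)-f(e^+)$. For a bond $\beta$, we define $\nabla_\beta f$ using a fixed orientation.

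Let $m_\beta$ be the number of open channels of $\beta$, so that $m_\beta$ edges cross $\beta$ in each direction. If $\beta$ meets $\Lambda$, let $c_\beta$ be the number of these $2m_\beta$ edges that are not in $H$. Otherwise put $c_\beta=2\mu$. We call $\beta$ \emph{intact} if $c_\beta\ge\mu$. Define
\[
\cE(f)=\sum_\beta c_\beta(\nabla_\beta f)^2,\qquad \cD_A(f)=\sum_{\beta\subset A\text{ intact}}(\nabla_\beta f)^2,\qquad \cD=\cD_{\Z^d}\le\cE/\mu .
\]
Finally, $B(x,r)=\{y\in\Z^d:|y-x|<r\}$.
\end{notation}

In the next definition and lemma, the states of the channels are fixed, and $\cP$ is a family of directed paths in $\Lambda$ in which no edge is used twice. We say that $\cP$ is \emph{realised} if each of its members is a segment of a trajectory.

\begin{defn}[Return function]
A function $f:\Z^d\to[0,1]$ supported in $\Lambda$ is a \emph{return function} for $\cP$ if
\begin{itemize}
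\item $\cE(f\wedge h)\le2h|\cP|$ for every $h\in(0,1]$, and
\item every $v$ with $f(v)>0$ is joined to the initial vertex of a member of $\cP$ by a lattice path on which $f\ge f(v)$.
\end{itemize}
\end{defn}

This notion depends on the configuration, through $\cE$.

\begin{lemma}[Departure]\label{l.departure}
Let $\mathcal B$ be an event on which all edges of $\cP$ lie in $H$, and on which every return function is at most $\eta$ at the final vertices of at least $k$ members of $\cP$. Then
\[
\P(\mathcal B\mid\cP\text{ is realised})\le\eta^k .
\]
\end{lemma}

\begin{proof}
Delete each path of $\cP$, and attach a new sink at its initial vertex and a new source at its final vertex. Given that $\cP$ is realised, the resulting circuit has a uniform matching. Reveal and delete its cycles. We will then reveal and delete the trajectories of new sources, one at a time. On $\mathcal B$, each of these trajectories ends at a new sink, and every deleted edge belongs to $H$.

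At any stage, let $f(v)$ be the probability that the walk on the current circuit, started at $v$, stops at a new sink. Put $f=0$ outside $\Lambda$ and at vertices with no edges left. We claim that $f$ is a return function on $\mathcal B$.

Give $f$ the value $1$ at the free end of each new sink, and $0$ at the free end of each new source. Let $\Phi(s)=s^2$ for $s\le h$ and $\Phi(s)=2hs-h^2$ for $s\ge h$. A check of cases gives
\[
(s'\wedge h-s\wedge h)^2\le\Phi(s')-\Phi(s)-\Phi'(s)(s'-s).
\]
Sum this over the edges of the current circuit, with $s=f(e^-)$ and $s'=f(e^+)$. The terms involving $\Phi'$ cancel, because $f$ is harmonic for the walk and $\Phi'(0)=0$. Since in-degrees equal out-degrees, the other terms add up to $\Phi(1)$ times the number of new sinks remaining. This is at most $2h|\cP|$. On $\mathcal B$, every edge outside $H$ is still present, so $\cE(f\wedge h)\le2h|\cP|$.

Next, let $f(v)>0$, and let $D$ be the set of vertices that can be reached from $v$ by directed paths on which $f\ge f(v)$. Suppose that no vertex of $D$ carries a new sink. By harmonicity, the walk cannot leave the set of maximisers of $f$ in $D$. This contradicts the fact that the walk stops, and the claim follows.

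At each of the first $k$ stages, choose an unused new source at whose head $f\le\eta$, by some fixed rule, and stop if there is none. By Proposition~\ref{p.walk}, the conditional probability that its trajectory ends at a new sink is at most $\eta$. On $\mathcal B$ we never stop early, and all $k$ trajectories end at new sinks.
\end{proof}

We now describe the geometry. Let $K$ be a large odd integer, to be fixed shortly. The \emph{blocks of level $j$} are the cubes of side $K^j$ centred at the points of $K^j\Z^d$. A block of level $j\ge1$ is the union of $K^d$ \emph{children} of level $j-1$. Two blocks of the same level are \emph{adjacent} if they share a face.

\begin{defn}[Good and clear blocks]
A vertex, or block of level $0$, is \emph{good} if all its bonds are intact. A block of higher level is \emph{good} if at most one of its children is not good. Other blocks are \emph{bad}. A block is \emph{clear} if it and all blocks containing it are good.
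\end{defn}

Only finitely many vertices are bad. Hence all blocks of high enough level are good, and only finitely many vertices fail to be clear. For a good block $Q$, define a probability measure $\nu_Q$ as follows. At level $0$ it is a point mass. At higher levels it is the average of $\nu_q$ over the good children $q$ of $Q$. We write $\nu_Qf$ for the mean of $f$.

We will use the fact that a rectangular grid of dimension at least three, with all sides at least two, stays connected when any two of its points are removed.

\begin{lemma}\label{l.blocks}
There is $C_1\ge4$, depending on $d$ but not on $K$, such that adjacent good blocks $Q,Q'$ of level $j$ satisfy
\[
(\nu_Qf-\nu_{Q'}f)^2\le\varepsilon^j\,\cD_{Q\cup Q'}(f)\quad\text{for all }f,\qquad\text{where }\varepsilon=C_1/K .
\]
\end{lemma}

\begin{proof}
The case $j=0$ is clear. For $j\ge1$, regard the children as points of a grid, with $Q'=Q+K\mathbf e$ for a unit vector $\mathbf e$. Let $x$ and $y$ be uniform good children of $Q$ and $Q'$. Choose $u$ uniformly among children of $Q$ such that $u$ differs in every coordinate from the bad child of $Q$, and $u+K\mathbf e$ differs in every coordinate from the bad child of $Q'$. (A condition is void if there is no bad child.) There are at least $(K-2)^d$ choices. Take $x,y,u$ independent.

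Go from $x$ to $u$ by changing one coordinate at a time, leaving until last a coordinate in which $x$ differs from the bad child. Continue straight to $u+K\mathbf e$, and then to $y$ by the reverse of the same rule. This path uses only good children. In each of its three parts, using a given step prescribes $d-1$ of the random coordinates. So each step is used with probability at most $CK^{1-d}$. By Cauchy--Schwarz,
\[
(\nu_Qf-\nu_{Q'}f)^2\le CK^{2-d}\sum_{q\sim q'}(\nu_qf-\nu_{q'}f)^2,
\]
where the sum is over adjacent good children. Each child lies in at most $2d$ such pairs, and $K^{2-d}\le K^{-1}$. The lemma follows by induction.
\end{proof}

Put $\kappa=K-1-2^d$, and fix $K$ so large that $\varepsilon\le1/4$ and $0<C_1/\kappa\le K^{-3/4}$. Constants may now depend on $K$.

Let $Q,Q'$ be adjacent blocks of level $j\ge1$, with $Q'$ good. Say that a good child $q$ of either block is \emph{linked} to $Q'$ if a chain of adjacent good children of $Q$ and $Q'$ joins it to the good children of $Q'$. Applying Lemma~\ref{l.blocks} along such chains gives
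\begin{equation}\label{e.link}
(\nu_qf-\nu_{Q'}f)^2\le C\varepsilon^j\,\cD_{Q\cup Q'}(f).
\end{equation}
When $q$ is a child of $Q'$, we may replace $\cD_{Q\cup Q'}$ by $\cD_{Q'}$. If $f$ has finite support, then $\nu_Qf\to0$ as the level of $Q$ tends to infinity. Summing \eqref{e.link} over the blocks that contain a clear block $Q'$ of level $j$, we obtain
\begin{equation}\label{e.top}
|\nu_{Q'}f|\le C\big(\varepsilon^j\cD(f)\big)^{1/2}.
\end{equation}

\begin{lemma}[Frontier]\label{l.frontier}
There is a constant $C_0$ with the following property. Let $Q$ be a bad block of level $j$ that is adjacent to a clear block. Then $Q$ contains a set $A$ of $2^j$ bad vertices such that
\begin{equation}\label{e.exposed}
\sum_{v\in A}f(v)\le C_0\big(|A|\,\cD(f)\big)^{1/2}\qquad\text{for all finitely supported }f .
\end{equation}
The set $A$ belongs to a deterministic family, depending only on $Q$, of at most $K^{2d2^j}$ sets.
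\end{lemma}

\begin{proof}
Call $(Q,Q')$ a \emph{frontier pair} if $Q$ is bad, $Q'$ is good, and the two are adjacent. Take a frontier pair of positive level, and let $\mathcal L$ be the set of children linked to $Q'$. Every child outside $\mathcal L$ that is adjacent to $\mathcal L$ is bad, so at most one such child lies in $Q'$.

We claim that at least two such children lie in $Q$. Otherwise, removing at most two children would separate $\mathcal L$ from all the others. The grid stays connected under this removal, so there would be no others, and $Q$ would have at most one bad child. This proves the claim. We thus obtain two frontier pairs $(q_1,q_1')$ and $(q_2,q_2')$, where $q_1\ne q_2$ are children of $Q$ and $q_1',q_2'$ are linked to $Q'$.

Start with the given block and its clear neighbour, and iterate. We obtain a binary tree with $2^{j-i}$ frontier pairs at level $i$, whose bad blocks are distinct. Let $A$ be the set of bad vertices at level $0$. Since $A$ is specified by $2^j-1$ choices of two children, it lies in a family of the stated size.

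For $v\in A$, write $f(v)$ as a telescoping sum along the good blocks of the pairs above $v$. The first difference is across an intact bond, because $v$ is adjacent to a good vertex. The later differences are bounded by \eqref{e.link}, and the last term by \eqref{e.top}. A pair of level $i$ lies above $2^i$ points of $A$, and each bond lies in a bounded number of pairs of each level. Cauchy--Schwarz at each level gives
\[
\sum_{v\in A}f(v)\le C\sum_{i=0}^j2^i\big(2^{j-i}\varepsilon^i\cD(f)\big)^{1/2}\le C_0\big(2^j\cD(f)\big)^{1/2},
\]
since $2\varepsilon\le1/2$.
\end{proof}

\begin{lemma}\label{l.exposed}
Let $A$ be a fixed finite set. The probability that all vertices of $A$ are bad and \eqref{e.exposed} holds is at most $e^{-c\mu|A|}$.
\end{lemma}

\begin{proof}
Call a vertex \emph{regular} if $3\mu/4\le m_\beta\le2\mu$ for all its bonds. A vertex is irregular with probability at most $e^{-c\mu}$, and these events are independent for vertices of the same parity. So the probability that more than half of $A$ is irregular is at most $2^{|A|}e^{-c\mu|A|/4}$. We may therefore fix the states of the channels, and assume that the set $A'$ of regular vertices of $A$ has $|A'|\ge|A|/2$.

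Let $\mathcal A$ be the event in the lemma. Each $v\in A'$ has between $\mu$ and $4d\mu$ incoming edges that are not loops. On $\mathcal A$, some bond at $v$ carries at least $\mu/2$ edges of $H$. Since $H$ is a union of cycles, at least $\mu/4$ of those incoming edges lie in $H$.

Let $k_0=\lfloor\delta\mu\rfloor$, where $\delta\in(0,1/8)$ is a small constant. At each $v\in A'$, choose $k_0$ of the incoming non-loop edges uniformly, independently of everything else. Let $\cP$ be the resulting family of $k_0|A'|$ one-edge paths, which is automatically realised. Let $\mathcal B=\mathcal A\cap\{\cP\subset H\}$. Then
\[
\P(\mathcal B)\ge(32d)^{-|\cP|}\,\P(\mathcal A).
\]
On $\mathcal B$, a return function has $\cD(f)\le2|\cP|/\mu$. So \eqref{e.exposed} gives
\[
\sum_{e\in\cP}f(e^+)\le k_0\sum_{v\in A}f(v)\le2C_0\sqrt\delta\,|\cP| .
\]
Hence $f(e^+)\le\eta:=4C_0\sqrt\delta$ for at least half of the edges $e\in\cP$. Choose $\delta$ so that $32d\sqrt\eta\le e^{-1}$. Lemma~\ref{l.departure}, applied for each value of $\cP$, gives $\P(\mathcal B)\le\eta^{|\cP|/2}$. Thus $\P(\mathcal A)\le e^{-|\cP|}\le e^{-c\mu|A|}$.
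\end{proof}

\begin{prop}\label{p.clear}
A given block of level $j$ fails to be clear with probability at most $e^{-c\mu2^j}$.
\end{prop}

\begin{proof}
If the block is not clear, consider the largest bad block containing it, and let $i\ge j$ be its level. The other children of its parent are clear, so Lemma~\ref{l.frontier} applies to it. By Lemma~\ref{l.exposed}, the probability in question is at most $\sum_{i\ge j}K^{2d2^i}e^{-c\mu2^i}$.
\end{proof}

The last lemma of the section says that a long path through clear blocks has large capacity. It will turn the energy bound on a return function into a pointwise bound.

\begin{lemma}\label{l.path}
Let $\gamma$ be a lattice path of diameter $K^j-1$, and suppose that every block of level $j$ that meets $\gamma$ is clear. Then $\gamma$ contains a clear vertex, and every finitely supported $f\ge0$ satisfies
\[
\Big(\min_\gamma f\Big)^2\le CK^{-3j/4}\,\cD(f).
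\]
\end{lemma}

\begin{proof}
We first show by induction that $\gamma$ contains a set $A$ of $\kappa^j$ clear vertices, with at most $\kappa^i$ of them in any block of level $i$. For $j=0$, the path is a single clear vertex.

For $j\ge1$, take a coordinate in which the diameter is attained. In this direction, $\gamma$ crosses at least $K-1$ complete layers of blocks of level $j-1$. It meets at most $2^d$ blocks of level $j$, so at least $\kappa$ of these layers contain no bad child of any of those blocks. In each of $\kappa$ such layers, choose a subpath of diameter $K^{j-1}-1$, and apply the inductive hypothesis to it. This gives $A$.

For $v\in A$, write $f(v)$ as a telescoping sum along the blocks containing $v$. At level $i$, we have $\sum_Q|A\cap Q|^2\le\kappa^j\kappa^{i\wedge j}$. By \eqref{e.link}, Cauchy--Schwarz and $\varepsilon\kappa\le C_1$,
\[
\kappa^j\min_\gamma f\le\sum_{v\in A}f(v)\le C\sum_{i\ge0}\big(\kappa^j\kappa^{i\wedge j}\varepsilon^i\cD(f)\big)^{1/2}\le C\big(\kappa^jC_1^j\,\cD(f)\big)^{1/2}.
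\]
The lemma follows because $C_1/\kappa\le K^{-3/4}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.classical}(2)]
Take $\cP=\{a\}$, and suppose that $a^+$ is clear. Let $f$ be a return function, and put $h=f(a^+)$. Lemma~\ref{l.path} with $j=0$, applied to $f\wedge h$, gives $h^2\le Ch/\mu$. So $h\le C/\mu$. By Lemma~\ref{l.departure} and Proposition~\ref{p.clear},
\[
\P(a\in H)\le C/\mu+2e^{-c\mu}.
\]
Now let $\Lambda$ increase to $\Z^d$.
\end{proof}

We record the origins and analogues of the steps above. Lemma~\ref{l.departure} is analogous to the frontier departure lemma of \cite{Ham13,HH19}, with Proposition~\ref{p.walk} in place of the independence of unexplored subtrees. Witnessing a bad block by a binary tree of bad vertices is a standard device in dependent percolation; see Sznitman \cite{Szn12} and R\'ath \cite{Rat15}. Choosing the tree on the frontier lets us do without a decoupling inequality. We understand that exposing the loops which avoid a marked set is also a feature of recent work on the quantum Heisenberg ferromagnet \cite{OAI26}; we use no result from that work.

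\section{Ohm's law and transport for high $\mu$}\label{s.ohm}

\subsection{Outline of Proof}

Given $H$, Proposition~\ref{p.walk} expresses the mean of $\cN$ through a voltage $w$ on the vertices. We test the resulting current against the classical voltage $f$. This gives the Ohmic value $\mu\,\cC$, two small errors, and the sum of the circulations $\sum_ew(e^-)\nabla_ef$ around the deleted cycles.

Lemma~\ref{l.extend} adjusts $w$ on damaged regions, so that its gradient is controlled on every bond. Lemma~\ref{l.young} bounds the circulation around a cycle by the numbers of annuli that it crosses at each scale. Lemma~\ref{l.cross} shows that few crossings of an annulus belong to cycles. The total number of crossings of an annulus is itself a conductance, so these estimates form a closed inequality.

\subsection{Proofs}

Let $\Gamma$ be the graph on $\Z^d$ formed by the bonds with $c_\beta>0$.

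\begin{lemma}\label{l.extend}
There are random weights $W_\beta\ge1$, with $\E W_\beta^k\le C(d,k)$ for every $k$, which have the following property. For every $w:\Z^d\to\R$ there is a function $\tilde w$ such that $\tilde w-w$ is constant on each component of $\Gamma$, vanishes at clear vertices, is at most $\sup w-\inf w$ in absolute value, and
\[
\sum_\beta\frac{(\nabla_\beta\tilde w)^2}{W_\beta}\le\frac{\cE(w)}\mu .
\]
\end{lemma}

\begin{proof}
By induction on the level, the clear vertices of two adjacent clear blocks are connected by intact bonds within the union of those blocks. So all clear vertices lie in one component of $\Gamma$, and the other components are finite. On the former, put $\tilde w=w$. In each finite component, choose a vertex $v$, let $v'$ be a clear vertex nearest to $v$, and put $\tilde w=w+w(v')-w(v)$ on that component.

For a bond $\beta$ with first endpoint $x$, let $J_\beta$ be the least $j$ such that all blocks of level $j$ meeting $B(x,3K^j)$ are clear. Let $\Omega_\beta$ be the union of these blocks. If $J_\beta=0$, then $\beta$ is intact and $\nabla_\beta\tilde w=\nabla_\beta w$.

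Suppose that $J_\beta=j\ge1$, and consider either endpoint of $\beta$. If its component reaches distance $K^j-1$ from it, then Lemma~\ref{l.path} shows that it is joined to a clear vertex by a path of $\Gamma$ in $\Omega_\beta$. Otherwise its component is finite, and both that component and the associated vertex $v'$ lie in $\Omega_\beta$. It follows that
\[
|\nabla_\beta\tilde w|\le3\sum_{\beta'\subset\Omega_\beta,\ c_{\beta'}>0}|\nabla_{\beta'}w|,
\qquad\text{and so}\qquad
\sum_{\beta:\,J_\beta=j}(\nabla_\beta\tilde w)^2\le CK^{2dj}\cE(w).
\]
Take $W_\beta=2$ if $J_\beta=0$, and $W_\beta=2^{j+1}CK^{2dj}\mu$ if $J_\beta=j\ge1$. Proposition~\ref{p.clear} gives $\P(J_\beta>j)\le Ce^{-c\mu2^j}$, which implies the moment bounds.
\end{proof}

\begin{defn}[Crossing]
Let $r\in\{1,2,4,\dots\}$. An \emph{$(x,r)$-crossing} is a directed path from $B(x,r)$ to the complement of $B(x,2r-1)$ whose intermediate vertices lie in neither of these two sets. Let $Z(x,r)$ be the number of such crossings that are segments of trajectories, and let $Y(x,r)$ be the number of those whose edges lie in $H$. Put
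\[
\sigma(r)=1+\frac{\E Z(0,r)}{\mu\,r^{d-2}} .
\]
\end{defn}

We write $\|\nabla f\|_{x,r}$ for the sum of $|\nabla_\beta f|$ over bonds in $B(x,50r)$. The next lemma is deterministic. Its proof is the successive refinement of Riemann sums used in Young's theory of integration \cite{You36}.

\begin{lemma}\label{l.young}
Let $\gamma$ be a closed directed lattice path, and let $Y_\gamma(x,r)$ be the number of $(x,r)$-crossings in it. For all functions $u$ and $f$,
\[
\Big|\sum_{e\in\gamma}u(e^-)\nabla_ef\Big|\le C\sum_r\sum_{x\in r\Z^d}Y_\gamma(x,r)\,r^{2-2d}\,\|\nabla u\|_{x,r}\|\nabla f\|_{x,r},
\]
where $r$ runs over the powers of two with $3r-2\le\diam\gamma$.
\end{lemma}

\begin{proof}
Ignore loops, and fix a starting point on $\gamma$. We define marks along one turn of $\gamma$. Every visit to a vertex is a $0$-mark. For $j\ge1$, the starting point is a $j$-mark, and each later $j$-mark is the first subsequent $(j-1)$-mark at distance at least $3\cdot2^j-2$ from the previous $j$-mark. By induction, cyclically consecutive $j$-marks are within distance $6\cdot2^j$.

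Let $u_j(y)$ and $f_j(y)$ be the averages of $u$ and $f$ over $B(y,2^j)$. If $(y_i)$ are the $j$-marks in cyclic order, put
\[
I_j=\sum_iu_j(y_i)\big(f_j(y_i)-f_j(y_{i+1})\big).
\]
Then $I_0$ is the sum to be bounded. If there is only one $j$-mark, as happens when $3\cdot 2^j-2>\diam\gamma$, then $I_j=I_{j+1}=0$.

Let $(y'_l)$ be the $(j+1)$-marks, and let $\hat y_i$ be the last $(j+1)$-mark at or before $y_i$. Summation by parts gives
\begin{align*}
I_j-I_{j+1}={}&\sum_i\big(u_j(y_i)-u_{j+1}(\hat y_i)\big)\big(f_j(y_i)-f_j(y_{i+1})\big)\\
&+\sum_l\big(u_{j+1}(y'_l)-u_{j+1}(y'_{l-1})\big)\big(f_j(y'_l)-f_{j+1}(y'_l)\big).
\end{align*}
Put $r=2^j$, and suppose that there are at least two $j$-marks. Every $j$-mark except the last lies in $B(x,r)$ for some $x\in r\Z^d$, and the stretch of $\gamma$ from it to the next $j$-mark contains an $(x,r)$-crossing. Charge the terms indexed by this mark to that crossing. Charge the terms of the last mark to the crossing of its predecessor.

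Each crossing receives at most four terms. Each factor of such a term is a difference of averages over two cubes in $B(x,50r)$ of radius at least $r$. By the $\ell^1$ Poincar\'e inequality on a cube, the two factors are at most $Cr^{1-d}\|\nabla u\|_{x,r}$ and $Cr^{1-d}\|\nabla f\|_{x,r}$ in absolute value. Summing over $j$ completes the proof.
\end{proof}

\begin{lemma}\label{l.cross}
Let $\overline W$ be the average of $W_\beta$ over the bonds in $B(x,50r)$. Then
\[
\E\big[Y(x,r)^2\,\overline W\big]\le C\mu^{1/4}\sigma(r)\,r^{2d-17/4}.
\]
\end{lemma}

\begin{proof}
We drop $(x,r)$ from the notation. Let $M$ be the number of edges leaving $B(x,r)$. Then $Y\le Z\le M$, and $M$ is binomial with mean of order $\mu r^{d-1}$. By Chernoff's bound,
\[
\E Z^2\le2\,\E M\,\E Z+\E\big[M^2;M>2\E M\big]\le C\mu^2\sigma(r)\,r^{2d-3}.
\]

Choose $j$ with $K^j\le r<K^{j+1}$. Let $\mathcal K$ be the event that all blocks of level $j$ meeting $B(x,3r)$ are clear. Fix the states of the channels, and let $\cP$ consist of one $(x,r)$-crossing in $\Lambda$, or of two edge-disjoint ones. Suppose that $\mathcal K$ holds and that a return function $f$ takes the value $h>0$ at the final vertex of a member of $\cP$. Then $f\ge h$ on a path from that vertex to $B(x,r)$. An initial part of this path has diameter $K^j-1$ and lies in $B(x,3r)$. Lemma~\ref{l.path}, applied to $f\wedge h$, gives $h^2\le Cr^{-3/4}h/\mu$. Hence
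\[
h\le\eta:=Cr^{-3/4}/\mu .
\]
Distinct $(x,r)$-crossings that are segments of trajectories are edge-disjoint. So Lemma~\ref{l.departure}, summed over $\cP$, gives $\E[Y;\mathcal K]\le\eta\,\E Z$ and $\E[Y(Y-1);\mathcal K]\le\eta^2\,\E Z^2$.

Since $2^j\ge r^c/2$, Proposition~\ref{p.clear} and Cauchy--Schwarz give $\E[M^2;\mathcal K^c]\le C$. Together these bounds yield
\[
\E Y^2\le C\sigma(r)\,r^{2d-9/2}.
\]
Finally, put $s=(\mu r)^{1/4}$. Then $\E[Y^2\overline W]\le s\,\E Y^2+\E[M^2\overline W;\overline W>s]$. The last term is at most $C$, because every moment of $\overline W$ is bounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.classical}(3)]
Fix a sample, and put $\lambda=\E\cN/(\mu\,\cC)$. All sums over edges in this proof run over the circuit of $\Lambda$.

\emph{Step 1: the voltage.} Condition on the states of the channels and on $H$, and let $\cT$ be the conditional mean of $\cN$. Call an edge \emph{red} if it lies on the path of a source coming from $\Lambda_1$. By Proposition~\ref{p.walk}, an edge $e\notin H$ is red with probability $\sum_{e_1}\cG(e_1,e)$, where $e_1$ runs over these sources and $\cG$ refers to the circuit with $H$ deleted. The walk chooses outgoing edges uniformly, so this probability depends only on $e^-$. Denote it by $w(e^-)$. We take $w=1$ on $\Lambda_1$, and $w=0$ on $\Lambda_0$ and at vertices of $\Lambda$ with no edges left.

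Let $f$ be any function equal to $1$ on $\Lambda_1$ and to $0$ on $\Lambda_0$. Then $\cN$ is the sum of $\nabla_ef$ over red edges, and so
\begin{equation}\label{e.current}
\cT=\sum_{e\notin H}w(e^-)\nabla_ef .
\end{equation}
The edges in this sum have equal in-degree and out-degree at every vertex of $\Z^d$. This has two consequences. First, the choice $f=w$ gives $\cT=\cE(w)/2$. Second, \eqref{e.current} is unchanged when $w$ is replaced by the function $\tilde w$ of Lemma~\ref{l.extend}. That lemma also gives
\begin{equation}\label{e.energy}
\E\sum_\beta\frac{(\nabla_\beta\tilde w)^2}{W_\beta}\le2\lambda\,\cC .
\end{equation}
Now let $f$ be the minimiser in the definition of $\cC$. Adding and subtracting the edges of $H$, we get
\begin{equation}\label{e.three}
\cT=\mu\sum_\beta\nabla_\beta\tilde w\,\nabla_\beta f+\sum_\beta(m_\beta-\mu)\nabla_\beta\tilde w\,\nabla_\beta f-\sum_{e\in H}\tilde w(e^-)\nabla_ef .
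\end{equation}

\emph{Step 2: the three sums.} Let $\mathsf Lf(x)=\sum_{y\sim x}(f(x)-f(y))$. This function vanishes on $\Lambda$. It is nonnegative on $\Lambda_1$ with total $\cC$, and nonpositive on $\Lambda_0$ with total $-\cC$. The first sum in \eqref{e.three} therefore equals $\cC+\sum_x(\tilde w-w)(x)\,\mathsf Lf(x)$. Since $|\tilde w-w|\le1$, and $\tilde w=w$ at clear vertices, its mean is within $2e^{-c\mu}\cC$ of $\cC$.

We have $\E(m_\beta-\mu)^4\le C\mu^2$, and so $\E[(m_\beta-\mu)^2W_\beta]\le C\mu$. By Cauchy--Schwarz and \eqref{e.energy}, the second sum has mean absolute value at most $C\sqrt{\mu\lambda}\,\cC$.

For the third sum, apply Lemma~\ref{l.young} to each cycle. With sums over the bonds of $B(x,50r)$,
\[
\|\nabla\tilde w\|_{x,r}\|\nabla f\|_{x,r}\le Cr^d\,\overline W^{1/2}\Big(\sum\frac{(\nabla_\beta\tilde w)^2}{W_\beta}\Big)^{1/2}\Big(\sum(\nabla_\beta f)^2\Big)^{1/2}.
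\]
These cubes have bounded overlap as $x$ ranges over $r\Z^d$. By Cauchy--Schwarz, Lemma~\ref{l.cross} and \eqref{e.energy}, the mean contribution of the scale $r$ is at most
\[
Cr^{2-d}\big(\mu^{1/4}\sigma(r)r^{2d-17/4}\big)^{1/2}\sqrt\lambda\,\cC=C\mu^{1/8}\sigma(r)^{1/2}r^{-1/8}\sqrt\lambda\,\cC .
\]
Let $\sigma_*$ be the largest value of $\sigma(r)$ with $3r-2\le\diam\Lambda$. Summing over $r$ and dividing \eqref{e.three} by $\mu\,\cC$, we arrive at
\begin{equation}\label{e.closed}
|\lambda-1|\le2e^{-c\mu}+C\big(\mu^{-1/2}+\mu^{-7/8}\sqrt{\sigma_*}\big)\sqrt\lambda .
\end{equation}

\emph{Step 3: $\sigma$ is bounded.} We have $\sigma(1)=1+2d$. For a power of two $R\ge2$, consider the sample with $\Lambda_1=B(0,R)$ and $\Lambda_0=\Z^d\setminus B(0,2R-1)$. Here $\cN=Z(0,R)$, and a linear test function gives $\cC\le CR^{d-2}$. So $\sigma(R)\le1+C\lambda$. Only scales $r\le R$ enter $\sigma_*$, because $\diam\Lambda\le4R-4$. Thus \eqref{e.closed} implies
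\[
\sigma(R)\le C+C\mu^{-7/4}\max_{r\le R}\sigma(r).
\]
Each $\sigma(r)$ is finite, so for large $\mu$ we conclude that $\sup_r\sigma(r)\le C$. Returning to \eqref{e.closed} for a general sample, we get $|\lambda-1|\le C\mu^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.classical}(4)]
Take $\Lambda=B(0,2R+T)$. Let $A$ be the set of clear vertices in $B(0,2R)$, and call an edge \emph{sound} if its tail lies in $A$ and it is not in $H$.

We first bound the number of pairs of sound edges $(e,e')$ with $e\to e'$ in the circuit of $\Lambda$. Condition on the channels and on $H$, and delete $H$. Let $\phi(v)$ be the mean number of sound edges traversed by the walk from $v$, counted with multiplicity. Put $\phi=0$ outside $\Lambda$ and at vertices with no edges left, and let $\Sigma=\sum_{v\in A}\phi(v)$. By Proposition~\ref{p.walk}, the conditional mean number of pairs is at most $N\Sigma$. The sum of $\nabla_e\phi$ over the remaining edges leaving $v\in\Lambda$ is the number of sound edges leaving $v$. Hence
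\[
\cE(\phi)=2\sum_{e\notin H}\phi(e^-)\nabla_e\phi\le2N\Sigma .
\]
Let $\psi$ be the decaying solution of $\mathsf L\psi=\one_A$ on $\Z^d$. The standard gradient bound for the lattice Green function gives
\[
|\nabla_\beta\psi|\le\alpha_\beta:=C\sum_{v\in B(0,2R)}\big(1+\operatorname{dist}(v,\beta)\big)^{1-d},\qquad \sum_\beta\alpha_\beta^2\le CR^{d+2}.
\]
The function $\tilde\phi$ of Lemma~\ref{l.extend} has finite support and agrees with $\phi$ on $A$. So $\Sigma=\sum_\beta\nabla_\beta\psi\,\nabla_\beta\tilde\phi$, and Cauchy--Schwarz gives $\Sigma^2\le(2N\Sigma/\mu)\sum_\beta\alpha_\beta^2W_\beta$. The mean number of pairs is therefore at most
\begin{equation}\label{e.pairs}
N\,\E\Sigma\le CN^2\mu^{-1}R^{d+2}\le CNt^{-2}R^{d+2}.
\end{equation}

Now consider the $N|B(0,R)|T$ pairs $(a,k)$ with $x_a\in B(0,R)$ and $0\le k<T$. Discard those for which $a$ or $\pi^k(a)$ is an unsound edge with tail in $B(0,2R)$. Each $\pi^k$ is a bijection. So by Proposition~\ref{p.classical}(2) and Proposition~\ref{p.clear}, the mean fraction discarded is at most $C/\mu\le1/4$.

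A remaining pair has $\ell(a)>T$, since a shorter cycle through $a$ would lie in $\Lambda$. By \eqref{e.pairs}, the remaining pairs for which $\pi^k(a)$ has its tail in $B(0,2R)$ make up a mean fraction at most $CR^2/(t^2T)\le1/4$. Every other remaining pair has $|x_{\pi^k(a)}-x_a|\ge R$. Since all ports are equivalent, this proves the claim.
\end{proof}

\section{Adaptation of Cardy's formula}\label{s.cardy}

In this section we prove Proposition~\ref{p.dictionary}. The networks in \cite{BCC02,Car05} have real scattering matrices at the vertices and $SU(2)$ disorder on the edges, so a short argument is needed to reach Haar symplectic scatterers.

Take a circuit. Give each vertex $v$ a real orthogonal matrix $O_v$, with rows indexed by outgoing edges and columns by incoming edges. Give each edge an independent Haar element of $SU(2)$. A wave in $\mathbb C^2$ is multiplied by these elements along the edges and is scattered by $O_v$ at $v$. Let $\tau(b,a)$ be the $2\times2$ block of the stationary scattering matrix from a source $a$ to a sink $b$.

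\begin{theorem}[Cardy \cite{Car05}; for vertices of in-degree two, \cite{BCC02}]\label{t.cardy}
We have
\[
\E\|\tau(b,a)\|^2=2\sum_\gamma\prod_v\omega_v(\gamma),
\]
where $\gamma$ runs over directed paths from $a$ to $b$ that repeat no edge. If the visits of $\gamma$ to $v$ enter by $i_1,\dots,i_k$ and leave by $o_1,\dots,o_k$ respectively, then
\[
\omega_v(\gamma)=\det\big(O_v(o_l,i_m)\big)_{l,m=1}^k\ \prod_{l=1}^kO_v(o_l,i_l).
\]
\end{theorem}

We need two cases. If $O_v$ is a $2\times2$ rotation with off-diagonal entries $\pm t$, then $\omega_v(\gamma)$ is the probability that $\gamma$ agrees at $v$ with a random bijection that is the transposition with probability $t^2$.

Next, let $O_v$ be Haar distributed in $O(N)$. By invariance under permutations of columns, the mean of $\omega_v(\gamma)$ is $1/k!$ times the mean square of a $k\times k$ minor. By the Cauchy--Binet formula, that mean square is $\binom Nk^{-1}$. So the mean of $\omega_v(\gamma)$ is $(N-k)!/N!$, which is the probability that $\gamma$ agrees at $v$ with a uniform bijection.

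Thus, in a circuit made of vertices of these two kinds, $\E\|\tau(b,a)\|^2$ is twice the probability that $a\to b$ in the corresponding random matching.

\begin{proof}[Proof of Proposition~\ref{p.dictionary}]
Replace each $S_x$ by a product $D_0O_1D_1\cdots O_kD_k$ of independent matrices, where the $O_i$ are Haar in $O(N)$ and the $D_i$ are diagonal with Haar $SU(2)$ entries. This gives a circuit of the kind just considered. Its classical model does not depend on $k\ge1$, because a product of independent uniform permutations is uniform.

The real orthogonal matrices and the diagonal unitary quaternion matrices generate $Sp(N)$, as one sees by taking commutators in the Lie algebra. By the Kawada--It\^o theorem \cite{KI40}, the convolution powers of a probability measure on a compact group converge weakly to Haar measure whenever its support contains the identity and generates the group. So our product converges in law to $S_x$ as $k\to\infty$.

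The conductance $g$ is a bounded function of the scatterers, and it is continuous where $\det(1-SV_{\Lambda\Lambda})\ne0$. This determinant is real analytic on the connected group $Sp(N)^\Lambda$, and it is nonzero at $S=1$ because $t>0$. Its zero set is therefore Haar null. Summing Theorem~\ref{t.cardy} over sources and sinks and letting $k\to\infty$ gives $\E g=2\E\cN$.

For \eqref{e.green}, we may work on a large torus. Indeed, both sides converge as the torus grows, because $z<1$ and $U$ has finite range. Put $s=\sqrt{1-z^2}$. At each port, just after the scatterer, insert a $2\times2$ rotation that couples the port to a new source and a new sink. The stationary equations are
\[
\psi=zU\psi+s\,\psi_{\rm in},\qquad \psi_{\rm out}=-sU\psi+z\,\psi_{\rm in}.
\]
For $b\ne a$, they give $\tau(b,a)=-s^2z^{-1}G_z(b,a)$. In the classical model, each new vertex diverts its port to the new source and sink with probability $s^2$. So the source at $a$ leads to the sink at $b$ with probability
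\[
s^4\,\E\sum_{1\le k<\ell(a)}z^{2k-2}\,\one\{\pi^k(a)=b\}.
\]
Theorem~\ref{t.cardy} and the same approximation of the scatterers prove \eqref{e.green} for $b\ne a$.

For $b=a$, the Schur complement formula gives $G_z(a,a)=(1-F)^{-1}$, where $F$ is a quaternion. It has modulus less than one because $zU$ is a strict contraction. Multiplying row $a$ of $U$ by $q\in SU(2)$ preserves the law of $U$ and replaces $F$ by $qF$. The average of $|1-qF|^{-2}=|\bar q-F|^{-2}$ over the unit sphere of $\R^4$ is a radial harmonic function of $F$ in the unit ball, so it equals $1$. Since $\|\cdot\|^2=2|\cdot|^2$ for quaternions, $\E\|G_z(a,a)\|^2=2$, as required.
\end{proof}

\begin{remark}\label{r.bcc}
A uniform permutation of $N$ objects can be built from independent random exchanges. For $k=N,\dots,2$ and $i=1,\dots,k-1$, exchange positions $i$ and $k$ with probability $1/(i+1)$. Replace each scatterer $S_x$ by the corresponding sequence of fixed $2\times2$ rotations. The result is a periodic network with two incoming and two outgoing edges at every node, in which the only disorder is the $SU(2)$ element on each edge. This is exactly the setting of \cite{BCC02}. By Theorem~\ref{t.cardy}, its mean conductance is again $2\E\cN$, so it too satisfies Theorem~\ref{t.main}(2).
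\end{remark}

\end{document}
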